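# Invariant Measures on Formal Completions of Kac–Moody Groups: the Affine and Indefinite Cases

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper settles Pickrell's conjectures on measures invariant under the unitary form of a symmetrizable Kac–Moody group. For every affine group, twisted or not, and every nonnegative level, the conjectures hold. The biinvariant measure on the formal completion is unique, it is determined up to the compact torus by its projection to the flag space, and its diagonal distribution is given by the affine **c**-function. For every group of indefinite type the existence conjectures fail: there is no invariant measure, even on the flag space.

## §0. General Introduction

The main theorem of [P1] produces a probability measure on the formal completion of a loop group which is biinvariant under the polynomial unitary loops. That paper conjectures that the measure is unique, predicts its diagonal distribution, and proposes analogues for all symmetrizable Kac–Moody groups. We decide each of these questions. Our references for the basic theory are [Kac], [KP] and Part I of [P1].

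### §0.1. Statement of results

Let $A$ be an indecomposable symmetrizable $n\times n$ generalized Cartan matrix, with $n<\infty$. Let $G$ be its Kac–Peterson group, $K$ the unitary form, $T=K\cap H$ the compact torus, and $C_0$ the identity component of the center. Write $\mathcal G$ for the formal completion and $\mathcal F=\mathcal G/\mathcal B^+$ for the formal flag space.

A point of the top stratum of $\mathcal G$ factors as
$$g=lhu,\qquad l\in\mathcal N^-,\ h\in H,\ u\in\mathcal N^+ .$$
Put $\sigma_\lambda(g)=h^\lambda$ and $X(g)=2\log|h|\in\mathfrak h_{\mathbb R}$. Then $|\sigma_\lambda|^2=e^{\lambda(X)}$ makes sense for every real weight $\lambda$. On $\mathcal G/C_0$ the function $X$ takes values in $\mathfrak a=\mathfrak h_{\mathbb R}/\text{center}$.

Throughout, $\Lambda$ is a real weight with all $\Lambda(h_i)\ge0$, and
$$\nu=\Lambda+\rho,\qquad \rho(h_i)=1 .$$
A probability measure $\mu$ on the top stratum of $\mathcal G/C_0$ is **$\Lambda$-biinvariant** if
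$$d\mu(kgk')=\Big|\frac{\sigma_\Lambda(kgk')}{\sigma_\Lambda(g)}\Big|^2d\mu(g),\qquad k,k'\in K. \tag{0.1.1}$$
It is **left $\Lambda$-invariant** if this holds for $k'=1$. The second notion also applies to $\mathcal F$.

Quasi-invariant measures are carried by the top stratum [P1, I, (3.1.1)]. So multiplying by $|\sigma_\Lambda|^2$ and normalizing turns the nonzero invariant bundle-valued measures of [P1] into the measures just defined.

**(0.1.2) Theorem.** *If $A$ is of indefinite type, there is no left $\Lambda$-invariant measure on $\mathcal F$. Consequently there is none on $\mathcal G/C_0$.*

Now let $A$ be affine, with null root $\delta=\sum a_i\alpha_i$. The Weyl group $W$ acts as a Euclidean reflection group on
$$E=\hat E/\mathbb R\delta,\qquad \hat E=\nu+\sum\mathbb R\alpha_i ,$$
with fundamental alcove $\mathcal A=\{\xi:\xi(h_i)>0\ \forall i\}$. The walls form finitely many parallel families $\{\ell_f\in\mathbb Z\}$, where $\ell_f$ is affine and $0<\ell_f<1$ on $\mathcal A$. Set
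$$\Pi(\xi)=\prod_f\sin\pi\ell_f(\xi).$$
For an untwisted loop group at level $k$, with dual Coxeter number $\dot g$ and long roots of square length 2, this is $\prod_{\dot\alpha>0}\sin\big(\pi(\xi,\dot\alpha)/(k+\dot g)\big)$.

**(0.1.3) Theorem.** *Suppose that $A$ is of affine type.*

*(a) There is exactly one left $\Lambda$-invariant measure on $\mathcal F$.*

*(b) There is exactly one $\Lambda$-biinvariant measure $\mu_\Lambda$ on $\mathcal G/C_0$.*

*(c) The projection $\mathcal G/TC_0\to\mathcal F$ is injective on a Borel set of full measure. It therefore induces an isomorphism of measure algebras.*

*(d) For complex $\xi$ with real part in $\mathcal A$,*
$$\int e^{(\xi-\nu)(X)}\,d\mu_\Lambda=\frac{\Pi(\nu)}{\Pi(\xi)} .$$

**(0.1.4) Corollary.** *(a) On an untwisted formal loop group, the Wiener measures converge weakly to $\mu_0$ as the temperature tends to infinity.*

*(b) Let $A$ be affine, and let $\Lambda,\lambda$ be dominant integral of the same level. For $v_j,w_j\in L(\lambda)$,*
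$$\int\langle gv_1,w_1\rangle\overline{\langle gv_2,w_2\rangle}\,\frac{d\mu_\Lambda}{|\sigma_\Lambda|^2}=\frac{\Pi(\Lambda+\rho)}{\Pi(\lambda+\rho)}\langle v_1,v_2\rangle\overline{\langle w_1,w_2\rangle}.$$
*Matrix coefficients of inequivalent modules of this level are orthogonal.*

Thus Conjectures (0.1.3) and (0.1.5) of [P1] are true in affine type and false in every indefinite type. Conjectures (0.1.6) and I, (3.2.1) of [P1] are true. By Euler's product for the sine, part (d) is Conjecture III, (4.4.6) of [P1], normalized to total mass one. Negative levels lie outside these conjectures and are not treated here.

### §0.2. Earlier work

Existence in affine type, including bundle-valued versions, is the subject of Pickrell's memoir [P2]; see also [P3]. I claim no priority for existence. An independent proof is included in order to cover all affine types and all real $\Lambda$ at once.

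In the survey [P4], uniqueness and the diagonal distribution are still conjectures. Existence in indefinite type is posed there as a question, with some doubt expressed.

The closest recent result is due to Baverez [B1]. For untwisted loop groups at strictly positive level, he proves existence and uniqueness of a measure on holomorphic forms in the disk with a one-sided covariance under analytic loops. This is a counterpart of (0.1.3)(a). It does not cover level zero, twisted groups, or the two-sided problem. To my knowledge (0.1.2), the uniqueness in (0.1.3)(b), and parts (c) and (d) are new.

### §0.3. Basic ideas and contents

Part I applies to all $A$. In §1 the Casimir operator turns invariance into a second order equation for each finite dimensional marginal. Related sums of integration by parts formulas appear in [B2].

In §2 we use the signature of this equation. In affine type it describes the stationary law of a contracting diffusion, of the kind familiar from Brownian motion on Borel subgroups ([BO], [Ch]). In indefinite type it forces certain matrix coefficients to fluctuate more than invariance allows.

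In §3 we split finitely many factors off the diagonal distribution. This is suggested by root subgroup factorization ([Lu], [PP]).

Part II concerns affine groups. In §4 we measure the departure of $g$ from unitarity by a random vector $Y$, using barycenters as in the reduction theory of cocycles [Z]. Two convexity inequalities of opposite sign force $Y=0$. Existence is proved in §5, by an argument modelled on the Mermin–Wagner theorem [MW].

# Part I. General Theory

## §1. The Casimir Identity

### §1.1. Notation

We take weights on the full Cartan subalgebra, so that the $\alpha_i$ are linearly independent. The invariant form satisfies $(\alpha_i,\alpha_i)>0$. Let $G_i\supset K_i$ be the copies of $SL_2\supset SU_2$ attached to $\alpha_i$. Let $\dot w\in K$ represent $w\in W$.

Let $*$ be the antilinear anti-involution with $e_i^*=f_i$. The form $\langle x,y\rangle=(x,y^*)$ is positive definite on $\mathfrak n^\pm$, and the integrable modules $L(\lambda)$ are unitary [Kac, 11.7]. Their matrix coefficients extend to $\mathcal G$. Every polynomial on $\mathcal N^-$ has the form $\langle lv_\lambda,v\rangle$, with $v_\lambda$ a unit highest weight vector.

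For $\eta\in\mathfrak g$, let $\hat\eta$ be the real vector field of the left action [P1, I, §1.6]. Along it, $l^{-1}\dot l$ and $h^{-1}\dot h$ are the components of $Ad(l^{-1})\eta$ in the completion of $\mathfrak n^-$ and in $\mathfrak h$.

Let $x_i$ be the coefficient of $f_i$ in $\log l$. For $k=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in K_i$,
$$x_i(kl)=\frac{c+dx_i}{a+bx_i},\qquad |\sigma_\lambda(kl)|=|a+bx_i|^{\lambda(h_i)}. \tag{1.1.1}$$

We also use the factorization $g=r^-g_ir^+$. Here $g_i\in G_iH$, and $r^\pm$ lie in the unipotent radicals of the two parabolics attached to $\alpha_i$. The map $g\mapsto g_i$ is $K_i\times K_i$-equivariant and preserves $X$.

Suppose that a compact group $\Gamma$ acts on a probability space, with $d\mu(\gamma x)=w_x(\gamma)\,d\mu(x)$. The cocycle identity and Fubini's theorem give
$$\int\phi\,d\mu=\int\frac{\int_\Gamma\phi(\gamma x)w_x(\gamma)\,d\gamma}{\int_\Gamma w_x(\gamma)\,d\gamma}\,d\mu(x). \tag{1.1.2}$$
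We call $w_x/\int w_x$ the *orbit density*.

### §1.2. Integration by parts

A *test function* is a function $\phi=\Psi(p_1(l),\dots,p_d(l),X)$, with $p_j$ polynomials and $\Psi\in C_c^\infty(\mathbb C^d\times\mathfrak a)$. On $\mathcal F$ the variable $X$ is omitted.

**(1.2.1) Lemma.** *Let $\mu$ be left $\Lambda$-invariant on $\mathcal F$ or $\mathcal G/C_0$. For a test function $\phi$ and $\eta\in\mathfrak k$, the function*
$$\nabla_\eta\phi=\hat\eta\phi+\phi\,\hat\eta\log|\sigma_\Lambda|^2$$
*is integrable and has integral zero.*

*Proof.* The span of the spaces $Ad(k)\mathfrak k_i$, $k\in K$, is stable under each $Ad\,K_j$, hence under each $ad\,\mathfrak k_j$. So it equals $\mathfrak k$. By linearity we may assume that $\eta$ generates a circle $\{k_t\}$ in a conjugate of some $K_i$.

A given matrix coefficient of $k_tg$ is then a trigonometric polynomial in $t$, of degree bounded independently of $g$. Hence $p_j(k_tg)$ and $e^{\alpha_j(X(k_tg))}$ are rational trigonometric functions of bounded degree. It follows that $\varphi(t)=\phi(k_tg)$ extends smoothly to the circle, with total variation bounded independently of $g$.

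Likewise
$$w(t)=|\sigma_\Lambda(k_tg)/\sigma_\Lambda(g)|^2=\prod_j|q_j(t)|^{2\Lambda(h_j)},$$
with $q_j$ nonzero trigonometric polynomials of bounded degree. Thus $w$ is absolutely continuous and has boundedly many intervals of monotonicity. Normalizing the $q_j$ and using compactness gives $\max w\le C\int w$. Therefore
$$\int|(\varphi w)'|\,dt\le C'\int w\,dt,\qquad\int(\varphi w)'\,dt=0 .$$
Since $(\varphi w)'=(\nabla_\eta\phi)(k_tg)\,w$, both claims follow from (1.1.2). //

### §1.3. The second order equation

Let $\mathcal N_m$ be the finite dimensional quotient of $\mathcal N^-$ retaining the roots $-\alpha$ with $\operatorname{ht}\alpha\le m$. Give weight $\alpha$ to the coordinates dual to $\mathfrak g_{-\alpha}$. Let $D_i$ be the holomorphic Euler field which multiplies a polynomial of weight $\sum m_j\alpha_j$ by $m_i$, and put $E_i=D_i+\bar D_i$.

Choose an orthonormal basis $\{f_a\}$ of $\mathfrak n^-$ consisting of root vectors, and put $e_a=f_a^*$. Let $F_a$ be the holomorphic part of $\hat f_a$. Define
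$$\mathcal D=\frac14\sum_{i,j}(\alpha_i,\alpha_j)E_iE_j-\sum_i(\nu,\alpha_i)E_i+2\sum_a\bar F_aF_a .$$
On $\mathcal N_m$ the last sum is finite.

**(1.3.1) Proposition.** *If $\mu$ is left $\Lambda$-invariant on $\mathcal F$, then $\int\mathcal D\phi\,d\mu=0$ for all $\phi\in C_c^\infty(\mathcal N_m)$.*

*Proof.* The holomorphic operators
$$\pi(\eta)=-\hat\eta^{1,0}-\Lambda\big([Ad(l^{-1})\eta]_0\big),$$
where $[\cdot]_0$ is the Cartan component, make the polynomials on $\mathcal N^-$ into the graded dual of the Verma module of weight $\Lambda$. A polynomial of weight $\gamma$ is a vector of weight $\gamma-\Lambda$. The Casimir operator acts by a scalar [Kac, 2.6], which is its value on the constants. This says
$$\sum(\alpha_i,\alpha_j)D_iD_j-2\sum(\nu,\alpha_i)D_i+2\sum_a\pi(e_a)\pi(f_a)=0. \tag{1.3.2}$$
A holomorphic differential operator which kills all polynomials has zero coefficients. So (1.3.2) also holds on smooth functions on $\mathcal N_m$.

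For $\eta\in\mathfrak k$ we have $-\nabla_\eta=\pi(\eta)-\overline{\pi(\eta^*)}$, and the right side is complex linear in $\eta$. By (1.2.1),
$$\int\pi(\eta)\psi\,d\mu=\int\overline{\pi(\eta^*)}\,\psi\,d\mu,\qquad\eta\in\mathfrak g,\ \psi\in C_c^\infty(\mathcal N_m).$$
Taking $\eta=e_a$ replaces $\pi(e_a)\pi(f_a)$ by $\bar F_aF_a$ under the integral. Taking $\eta=h_i$ replaces $\sum_j(\alpha_i,\alpha_j)D_j$ by its conjugate. The first term of (1.3.2) may therefore be replaced by $\frac14\sum(\alpha_i,\alpha_j)E_iE_j$. Now apply (1.3.2) to a real $\phi$, integrate, and take real parts. //

## §2. Measures on the Formal Flag Space

In this section $\mu$ denotes a left $\Lambda$-invariant measure on $\mathcal F$.

### §2.1. Uniqueness

**(2.1.1) Proposition.** *If $A$ is of finite or affine type, there is at most one such $\mu$.*

*Proof.* The matrix $(\alpha_i,\alpha_j)$ is positive semidefinite. So on $\mathcal N_m$ we have $\mathcal D=\sum V_j^2+V_0$, where the $V_j$ are generators of the action of $\mathcal N_m\rtimes\mathbb R^n$ by left translations and dilations. The martingale problem for $\mathcal D$ is therefore well posed. Its solution is obtained by letting a Brownian motion with drift on this group act on the initial point:
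$$l_t=n_t\,\delta_t(l_0).$$
Here $(n_t,\delta_t)$ is independent of $l_0$. The dilation $\delta_t$ multiplies coordinates of weight $\alpha$ by $\exp(B^\alpha_t-t(\nu,\alpha))$, where $B^\alpha$ is a possibly degenerate Brownian motion.

Since $(\nu,\alpha)>0$, we have $\delta_t(l_0)\to1$ almost surely. For $\phi\in C_c(\mathcal N_m)$, uniform continuity gives $\mathbb E\phi(l_t)-\mathbb E\phi(n_t)\to0$. So there is at most one stationary law.

Echeverría's theorem [EK, Ch. 4, Thm. 9.17] says that a probability measure which annihilates $\mathcal DC_c^\infty$ is the marginal of a stationary solution of the martingale problem. By (1.3.1) this applies to the image of $\mu$ in each $\mathcal N_m$. These images determine $\mu$. //

### §2.2. Ratios of polynomials are spread out

Now let $A$ be arbitrary.

**(2.2.1) Lemma.** *Let $p,q$ be polynomials on $\mathcal N^-$ of weights $\gamma,\gamma'$, nonzero almost everywhere. Then*
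$$(\gamma-\gamma',\gamma-\gamma')\int\frac{|p|^2|q|^2}{(|p|^2+|q|^2)^2}\,d\mu\le2\max\{(\nu,\gamma),(\nu,\gamma')\}.$$

*Proof.* Choose $m\ge\operatorname{ht}\gamma,\operatorname{ht}\gamma'$. Let $\{p_j\}$ consist of $p$, $q$, and $\epsilon$ times a homogeneous basis of the polynomials whose weights have height at most $m$. Their span contains $1$ and the coordinates of $\mathcal N_m$, and it is stable under the $D_i$ and $F_a$.

Hence $V=\log\sum|p_j|^2$ is smooth, proper and bounded below on $\mathcal N_m$. Moreover $E_iV$, $F_aV$ and $\mathcal DV$ are bounded. Apply (1.3.1) to $R\chi(V/R)$, where $\chi\in C_c^\infty(\mathbb R)$ is the identity near $0$. Letting $R\to\infty$ gives $\int\mathcal DV\,d\mu=0$.

The function $V$ is plurisubharmonic, so $\bar F_aF_aV\ge0$. Let $\gamma_j$ be the weight of $p_j$, and put $w_j=|p_j|^2e^{-V}$ and $\bar\gamma=\sum w_j\gamma_j$. Computing the Euler terms gives
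$$\mathcal DV\ge\sum w_j(\gamma_j,\gamma_j)-(\bar\gamma,\bar\gamma)-2(\nu,\bar\gamma).$$
Integrate, and let $\epsilon\to0$ using bounded convergence. //

### §2.3. Extremal matrix coefficients

The polynomial $p_w(l)=\sigma_\rho(\dot w^{-1}l)$ has weight $\rho-w\rho$. By quasi-invariance it is nonzero almost everywhere.

**(2.3.1) Lemma.** *There is $C=C(A,\Lambda)$ such that, if $w$ is a product of $L\ge1$ simple reflections, then*
$$\mu\{\,|\log|p_w|^2|>CL^2\}\le1/4 .$$

*Proof.* By (1.1.1) and telescoping, $\log|p_w|^2$ is a sum of $L$ terms $\log|x_i(\dot vl)|^2$, where each $v$ has length less than $L$.

Fix one term. The $K_i$-orbit density of $\dot v_*\mu$ is proportional to $\omega(k)=|\sigma_\Lambda(\dot v^{-1}kl)|^2$. The extremal vectors $\dot vv_{\Lambda_j}$ of the fundamental modules are all highest or all lowest for $G_i$. Thus $\omega$ is a function on $\mathbb P^1$, and in any unitary affine coordinate $z$,
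$$(1+|z|^2)^D\omega(z)=\prod_j|q_j(z)|^{2\Lambda(h_j)},\qquad D=|(v\Lambda)(h_i)|\le C_1^L,$$
with $q_j$ polynomials. The right side is subharmonic, so
$$\int\omega\,dk\ \ge\ \omega(0)\int(1+|z|^2)^{-D-2}\frac{d^2z}{\pi}=\frac{\omega(0)}{D+1}.$$
The origin of the coordinate was arbitrary, so the orbit density is at most $D+1$.

For Haar distributed $k$, the point $x_i(kl)$ is uniform on $\mathbb P^1$. Therefore
$$\mu\{\,|\log|x_i(\dot vl)|^2|>t\}\le2(D+1)e^{-t}.$$
Take $t=CL$ and sum over the $L$ terms. //

### §2.4. Proof of (0.1.2)

Since $A$ is indefinite, there is $\theta=\sum\theta_ih_i$ with $\theta_i>0$, $\sum\theta_i=1$ and $\alpha_i(\theta)\le-\epsilon<0$ for all $i$ [Kac, Thm. 4.3].

Put $w_0=1$ and $w_{j+1}=r_{i_j}w_j$, where $i_j$ maximizes $(w_j\rho)(h_i)$. Call the maximum $m_j$. Then $w_{j+1}\rho=w_j\rho-m_j\alpha_{i_j}$, and by induction
$$m_j\ge(w_j\rho)(\theta)\ge1+\epsilon\sum_{k<j}m_k .$$
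Hence $m_j\ge(1+\epsilon)^j$, and $\operatorname{ht}(\rho-w_{j+1}\rho)\le(1+\epsilon^{-1})m_j$.

Apply (2.2.1) to $p_{w_j}$ and an arbitrary positive multiple of $p_{w_{j+1}}$. Their weights differ by $m_j\alpha_{i_j}$, and the right side is $O(m_j)$. So
$$S_j=\log|p_{w_{j+1}}/p_{w_j}|^2$$
lies in any given unit interval with probability $O(1/m_j)$.

By (2.3.1), $|S_j|\le2C(j+1)^2$ with probability at least $1/2$. Thus $1/2=O(j^2/m_j)$, which is false for large $j$. //

## §3. Factoring the Diagonal Distribution

For $v\in W$ let $R(v)=\{\tau>0:v\tau<0\}$, and let $h_\tau$ denote the coroot of $\tau$.

**(3.1) Proposition.** *Let $\mu$ be left $\Lambda$-invariant on $\mathcal G/C_0$, and let $v\in W$. There is a probability measure $m_v$ on $\mathfrak a$ such that*
$$\int e^{(\xi-\nu)(X)}d\mu=\prod_{\tau\in R(v)}\frac{\nu(h_\tau)}{\xi(h_\tau)}\int_{\mathfrak a}e^{\xi-\nu}\,dm_v$$
*for all $\xi\in\nu+\sum\mathbb R\alpha_i$ with every $\xi(h_i)>0$.*

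*Proof. Step 1: coordinates.* Put
$$\mathfrak s=\bigoplus_{\tau\in R(v)}\mathfrak g_{-\tau},\qquad S=\exp\mathfrak s,\qquad\mathcal N'=\dot v^{-1}\mathcal N^-\dot v .$$
Each $l\in\mathcal N^-$ is uniquely $sl'$ with $s\in S$ and $l'\in\mathcal N^-\cap\mathcal N'$, and $s$ is polynomial in $l$.

Let $Z=\{g:s(g)=1\}$. Since $\mathcal N'=(\mathcal N'\cap\mathcal N^-)(\mathcal N'\cap\mathcal N^+)$, left multiplication by $H\mathcal N'$ preserves $Z$, and $\mathcal N'$ does not change $X$ on $Z$.

For a reduced expression $v^{-1}=r_{i_1}\cdots r_{i_d}$, the formula
$$s\dot v^{-1}=e^{\zeta_1f_{i_1}}\dot r_{i_1}\cdots e^{\zeta_df_{i_d}}\dot r_{i_d} \tag{3.2}$$
gives polynomial coordinates on $S$ in which Haar measure is Lebesgue measure. Applying the Iwasawa decompositions of the $G_{i_j}$ from left to right, we obtain
$$s=y(s)b(s),\qquad y(s)\in K,\quad b(s)\in e^{P(s)/2}\mathcal N',\quad P(s)\in\mathfrak h_{\mathbb R}.$$
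Here $y(s)\dot v^{-1}$ is a product of smooth maps into the $K_{i_j}$. Every $g$ in the top stratum is uniquely $y(s)z$ with $z\in Z$, and
$$X(g)=X(z)-P(s). \tag{3.3}$$

*Step 2: independence.* Let $t_j$ be the real coordinates from (3.2), and let $\partial_j$ be the derivative at fixed $z$. Then $\partial_j$ is the action of $\eta_j=(\partial_jy)y^{-1}$. This is a finite combination of fixed elements of $\mathfrak k$ with smooth coefficients depending on $s$.

Let $\phi$ be a smooth compactly supported function of $(s,X(z))$. Apply (1.2.1) to $\phi$ times each coefficient, and add:
$$\int\Big(\partial_j\phi+\phi\,\partial_j\log|\sigma_\Lambda|^2+\phi\sum_k\Theta^k(\partial_k\eta_j)\Big)d\mu=0, \tag{3.4}$$
where $\Theta^k(\eta)=(\hat\eta t_k)(g)$.

Let $\theta_z(\eta)$ be the $\mathfrak s$-component of $Ad(l(z)^{-1})\eta$. It vanishes exactly when $\hat\eta$ is tangent to $Z$ at $z$. Since $\Theta(\eta_k)$ is the $k$th basis vector,
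$$\Theta=\mathsf M^{-1}\circ\theta_z\circ Ad(y^{-1}),\qquad\mathsf M=\big(\theta_z(y^{-1}\partial_ky)\big)_k .$$
Now $Ad(y^{-1})\partial_k\eta_j=\partial_j(y^{-1}\partial_ky)$. So the last sum in (3.4) equals
$$\operatorname{tr}(\mathsf M^{-1}\partial_j\mathsf M)=\partial_j\log|\det\mathsf M| .$$

We have $y^{-1}dy=Ad(b)(s^{-1}ds)-(db)b^{-1}$, and $\theta_z$ kills the Lie algebra of $H\mathcal N'$. The compression of $Ad(l(z)^{-1}b)$ to $\mathfrak s$ is triangular when the roots are ordered by the height of $v\tau$. Its diagonal entries are $e^{-\tau(P)/2}$. Since $\sum_{R(v)}\tau=\rho-v^{-1}\rho$, the real determinant $|\det\mathsf M|$ is a constant times $e^{-(\rho-v^{-1}\rho)(P)}$.

Together with (3.3), this turns (3.4) into
$$\int(\partial_j\phi+\phi\,\partial_j\log p)\,d\mu=0,\qquad p(s)=e^{-(\nu-v^{-1}\rho)(P(s))}.$$
Thus $p^{-1}$ times the joint law of $(s,X(z))$ is invariant under translation of the $t_j$. So $s$ and $X(z)$ are independent, and $s$ has density proportional to $p$. Let $m_v$ be the law of $X(z)$.

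*Step 3: the integral over $S$.* By (3.3) it remains to show that
$$\int_Se^{-(\xi-v^{-1}\rho)(P)}\,ds=\prod_{\tau\in R(v)}\frac{\pi}{\xi(h_\tau)} .$$
This is the Gindikin–Karpelevich formula, and its usual proof [H, Ch. IV, §6] applies. Define $\varphi_\lambda(kan^-)=a^{-2(\lambda-\rho)}$ on $G=K\exp(\mathfrak h_{\mathbb R})N^-$. The integrand is $\varphi_{v\xi}(s\dot v^{-1})$. For $\lambda(h_i)>0$,
$$\int_{\mathbb C}\varphi_{r_i\lambda}(x\,e^{\zeta f_i}\dot r_i)\,d^2\zeta=\frac{\pi}{\lambda(h_i)}\varphi_\lambda(x).$$
Indeed both sides transform alike under $K$ on the left and $B^-$ on the right, and at $x=1$ the integrand is $(1+|\zeta|^2)^{-\lambda(h_i)-1}$. Now integrate out $\zeta_d,\dots,\zeta_1$ in (3.2). //

# Part II. Loop Groups

From now on $A$ is affine. We identify $\mathfrak a$ with the hyperplane $\{\delta=0\}$ in $\hat{\mathfrak a}=\operatorname{Hom}(\sum\mathbb R\alpha_i,\mathbb R)$.

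## §4. Uniqueness and the Diagonal Distribution

Let $\mu$ be any $\Lambda$-biinvariant measure, and put
$$M(\xi)=\int e^{(\xi-\nu)(X)}d\mu\in(0,\infty],\qquad\xi\in E .$$

### §4.1. Reflection in the walls

Fix $i$. Put $L_i=G_iH/C_0$ and $\nu_i=\nu-\frac12\Lambda(h_i)\alpha_i$. Then $\nu_i\in\mathcal A$ and $\nu_i(h_i)=1$.

Define $\mathsf H:L_i\to\mathfrak a$ by $m\in K_iT\,e^{\mathsf H(m)/2}\exp(\mathbb Ce_i)$. Let $e^{\pm u/2}$ be the singular values of the $SL_2$ part $m'$ of $m$, and let $m^\perp$ be the component of $\mathsf H(m)$ in $\ker\alpha_i$. For Haar distributed $k\in SU_2$, the squared length of the first column of $m'k$ is uniform on $[e^{-u},e^u]$. Hence
$$\omega_\xi(m):=\int_{K_i}e^{(\xi-\nu_i)(\mathsf H(mk))}dk=e^{(\xi-\nu_i)(m^\perp)}\,\frac{\sinh(\xi(h_i)u)}{\xi(h_i)\sinh u}. \tag{4.1.1}$$
In particular $\omega_{r_i\xi}=\omega_\xi$.

**(4.1.2) Lemma.** *$M$ is finite on $\mathcal A$. The function $\Phi=M\Pi$ extends from $\mathcal A$ to a positive, $W$-invariant, real analytic function on the set $E^\circ$ of points lying on at most one wall.*

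*Proof.* The measure $e^{(\nu_i-\nu)(X)}\mu$ is $K_i\times K_i$-invariant. Average over this group, using $\int_{SU_2}|k_{11}|^{2(s-1)}dk=1/s$. For $\xi(h_i)>0$ we obtain
$$\xi(h_i)M(\xi)=M_i(\xi):=\int\omega_\xi(g_i)\,e^{(\nu_i-\nu)(X)}d\mu .$$
The function $M_i$ is $r_i$-invariant and is the Laplace transform of a positive measure.

The set $D=\{\xi\in\mathcal A:M(\xi)<\infty\}$ is convex and contains $\nu$. If $\xi\in D$, then $M_i$ is finite on $[\xi,r_i\xi]$. Let $p_i$ be the orthogonal projection onto the $i$th wall. Since $\alpha_i(h_j)\le0$ for $j\ne i$, the segment $[\xi,p_i\xi)$ lies in $\mathcal A$, hence in $D$. So $p_i\bar D\subset\bar D$.

Given a vertex of $\mathcal A$, the nearest point of $\bar D$ must be fixed by $p_i$ for every wall through that vertex. It is therefore the vertex itself. Thus $\bar D=\bar{\mathcal A}$, and convexity gives $D=\mathcal A$.

Finally, $M_i\cdot\Pi/\xi(h_i)$ is positive, analytic and $r_i$-invariant on the interior of $\bar{\mathcal A}\cup r_i\bar{\mathcal A}$, and it equals $\Phi$ on $\mathcal A$. This gives the extension. //

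### §4.2. The departure from unitarity

A function $f$ is *invariant* if, for each $k\in K$, $f(kg)=f(g)$ almost everywhere. If $f\ge0$ is bounded and invariant, then (2.1.1) shows that $f\mu$ and $(\int f\,d\mu)\mu$ have the same projection to $\mathcal F$. Hence
$$\text{every invariant function is independent of }l. \tag{4.2.1}$$

**(4.2.2) Lemma.** *There is an invariant function $Y$ with values in $\hat{\mathfrak a}$ such that*

*(i) $X-Y$ is a function of $l$;*

*(ii) $\delta(Y)$ is a constant $t$;*

*(iii) $M_Y(\xi)=\int e^{(\xi-\nu)(Y)}d\mu$ is $W$-invariant on $\hat E$.*

*Proof.* Fix $i$, and let $\mu^i=e^{(\nu_i-\nu)(X)}\mu/M(\nu_i)$. This probability measure satisfies (0.1.1) with the weight $\nu_i-\rho$, which vanishes on $h_i$. So it is right $K_i$-invariant, and its left Radon–Nikodym derivatives depend only on the factor $r^-$ in $g=r^-g_ir^+$.

Left multiplication by $k\in K$ takes $(r^-,g_i)$ to $(\tilde r^-,cg_i)$, where $\tilde r^-$ and $c\in L_i$ depend only on $k$ and $r^-$. Therefore $c$ carries the conditional law of $g_i$ given $r^-$ to the conditional law given $\tilde r^-$.

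The space $L_i/K_iT$ is the product of hyperbolic 3-space and a Euclidean space. Every probability measure $\lambda$ on it has a center, the unique minimum of the proper strictly convex function
$$x\mapsto\int\Big(\sqrt{1+d(x,y)^2}-d(o,y)\Big)d\lambda(y).$$
The center is a Borel and $L_i$-equivariant function of $\lambda$. Let $\beta(r^-)K_iT$ be the center of the conditional law of $g_iK_iT$, and put
$$Y^i(g)=\mathsf H\big(\beta(r^-)^{-1}g_i\big).$$
Then $Y^i$ is invariant. Also $Y^i-X=\mathsf H(\beta(r^-)^{-1}e^{x_if_i})$ is a function of $l$.

Each difference $Y^i-Y^j$ is an invariant function of $l$, so it is constant by (4.2.1). Define $Y$ by $\alpha_i(Y)=\alpha_i(Y^i)$ for all $i$. Then $Y-Y^i$ is a constant vector in $\ker\alpha_i$. This proves (i) and (ii).

By (4.2.1), $Y$ is independent of $X-Y$. Hence $M_Y(\nu_i)<\infty$, and
$$M_Y(\xi)=M_Y(\nu_i)\int e^{(\xi-\nu_i)(Y)}d\mu^i .$$
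Average the integrand over right translations by $K_i$, which fix $r^-$. The result is
$$e^{(\xi-\nu_i)(Y-Y^i)}\,\omega_\xi\big(\beta(r^-)^{-1}g_i\big).$$
This is $r_i$-invariant in $\xi$, which proves (iii). //

### §4.3. Two convexity inequalities

**(4.3.1) Proposition.** *$Y=0$ almost everywhere, and $\Phi$ is constant.*

*Proof.* Put $Z_i=\nu(h_i)\alpha_i(Y)$. Then $\int e^{-Z_i}d\mu=M_Y(r_i\nu)=1$, so
$$t=\int\sum_i\frac{a_i}{\nu(h_i)}\big(e^{-Z_i}-1+Z_i\big)d\mu .$$
Thus $t\ge0$, and $t=0$ only if $Y=0$. We now prove that $t\le0$.

We have $M_Y(\xi+s\delta)=e^{st}M_Y(\xi)$. The convex hull of $W\nu+\mathbb R\delta$ is $\hat E$, so $M_Y$ is finite and analytic everywhere. With $\kappa=(\nu,\delta)>0$, the function
$$\log M_Y(\xi)-\frac{t}{2\kappa}(\xi,\xi) \tag{4.3.2}$$
descends to a $W$-invariant function on $E$.

Let $\theta\in\sum\mathbb R\alpha_i$ represent a translation of $E$ which belongs to $W$ and is parallel to no wall. For generic $\xi_0\in\mathcal A$, the line $\xi_s=\xi_0+s\theta$ stays in $E^\circ$. Let $\{s_j\}$ be the times at which it crosses walls. This set is discrete and has period 1. Put
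$$f(s)=\Phi(\xi_s)/M_Y(\xi_s).$$
By (4.1.2) and (4.3.2), $f$ is positive and analytic, and $(\log f)''$ has period 1 and mean $-t(\theta,\theta)/\kappa$.

The image of $\mu$ under $g\mapsto g\,e^{-Y^1(g)/2}$ is left $\Lambda$-invariant. Its variable $X$ is $X-Y$ plus a constant. By independence, the Laplace transform of $X-Y$ is $M/M_Y$.

Fix an integer $m>0$, and choose $v$ with $\xi_{2m}\in v^{-1}\mathcal A$. Then $R(v)$ indexes the walls crossed for $0<s<2m$. Apply (3.1) to the image measure. It shows that
$$\psi(s)=\frac{f(s)}{\Pi(\xi_s)}\prod_{0<s_j<2m}(s_j-s)$$
agrees near $s=0$ with the Laplace transform of a positive measure on $\mathbb R$.

The function $\psi$ is analytic on $[0,2m]$. By Landau's theorem, such a transform is singular at each finite endpoint of its interval of convergence [Wi, Ch. II, §5]. So the transform converges on $[0,2m]$, and $\psi$ is log-convex there. Since $(\log|\Pi(\xi_s)|)''=-\sum_j(s-s_j)^{-2}$, this means
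$$(\log f)''(s)\ge-\sum_{s_j\notin[0,2m]}(s-s_j)^{-2}.$$
For $s\in[m,m+1]$ the right side is $O(1/m)$. By periodicity, $(\log f)''\ge0$ everywhere. Its mean is $-t(\theta,\theta)/\kappa$, so $t\le0$.

Therefore $t=0$, $Y=0$, and $(\log f)''=0$. Now $\log\Phi(\xi_s)$ is both affine and periodic, hence constant. The admissible $\theta$ span the directions of $E$, so $\Phi$ is constant. //

Since $\Phi(\nu)=\Pi(\nu)$, this proves the formula (0.1.3)(d) for real $\xi\in\mathcal A$, for any $\Lambda$-biinvariant measure. The complex case follows by analytic continuation.

### §4.4. Recovering $g$ from its flag

Let $\mu',\mu''$ be $\Lambda$-biinvariant, and let $\mu$ be their average. By (4.3.1) there is a Borel function $X^0$ on $\mathcal F$ with $X(g)=X^0(g\mathcal B^+)$ for $\mu$-almost every $g$.

Let $\mathcal S$ be the set of $g$ such that, for every word $i_1,\dots,i_d$ and Haar almost every $k=k_1\cdots k_d$ with $k_j\in K_{i_j}$, the point $gk$ lies in the top stratum and
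$$X(gk)=X^0(gk\mathcal B^+).$$
The set $\mathcal S$ is Borel and right $T$-invariant. By right quasi-invariance and Fubini's theorem, $\mu(\mathcal S)=1$.

**(4.4.1) Lemma.** *If $g$ and $gb$ lie in $\mathcal S$, with $b\in\mathcal B^+$, then $b\in TC_0$.*

*Proof.* For $k\in K$ write $bk=k'b_k$, with $k'\in K$ and $b_k\in\mathcal B^+$. For a fixed word, $kT\mapsto k'T$ is induced by the action of $b$ on the Bott–Samelson manifold. This action is a diffeomorphism, so it preserves null sets. Hence for almost every $k$,
$$X(gk')+X(b_k)=X(gbk)=X^0(gk'\mathcal B^+)=X(gk')\quad\text{in }\mathfrak a .$$
By continuity, $X(b_k)=y(k)c$ for every $k\in K$, where $c$ is the canonical central element and $y(k)$ is real. That is,
$$\|bkv_{\Lambda_j}\|^2=e^{y(k)\Lambda_j(c)} .$$
The left side is right $K_i$-invariant for $i\ne j$, and every $\Lambda_j(c)$ is positive. So $y$ is right invariant under all the $K_i$, and is constant.

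After changing $b$ by an element of $C_0$, we have $\|bx\|=\|x\|$ on each cone $Gv_{\Lambda_j}=\mathbb C^*Kv_{\Lambda_j}$. The expression $\langle bx,bx'\rangle-\langle x,x'\rangle$ is holomorphic in $x$ and antiholomorphic in $x'$, when both are parameterized by products of the $G_i$. It vanishes on the diagonal, so it vanishes identically.

The cone spans $L(\Lambda_j)$, so $b$ is an isometry of each fundamental module. A triangular isometry is diagonal, and the sum of these modules is faithful. Hence $b\in T$. //

Thus $\mathcal S/T\to\mathcal F$ is injective, which proves (0.1.3)(c). The measures $\mu'$ and $\mu''$ are carried by $\mathcal S$, are right $T$-invariant, and have the same projection to $\mathcal F$ by (2.1.1). Hence $\mu'=\mu''$.

## §5. Existence of Invariant Measures

### §5.1. A compactness result

The treatment of $l$ in the next lemma follows [P1, I, (3.3.8)].

**(5.1.1) Lemma.** *Let $\mu_N$ be probability measures on the top stratum of $\mathcal G/C_0$. Suppose that, for each $i$, $\mu_N$ is within $o(1)$ in total variation of a probability measure satisfying (0.1.1) for $k,k'\in K_i$. Then $\mu_N$ converges weakly to a $\Lambda$-biinvariant measure.*

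*Proof.* When working with $K_i$ we may replace $\mu_N$ by the nearby measure. Then $x_i$ has a fixed absolutely continuous law, and the left orbit densities are at most $\Lambda(h_i)+1$.

We show by induction on $m\geq 2$ that the coordinates of $\log l$ of height $m$ are tight. Write $l=e^re^{x_if_i}$, so that $K_i$ acts on $r$ by $Ad$. The coordinates of $r$ and of $\log l$ differ by polynomials in lower coordinates.

Let $f\notin\mathbb Cf_i$ be a negative root vector of height $-(m-1)$. The functions $\psi(k)=\langle Ad(k)r,f\rangle$ lie in a fixed finite dimensional space of analytic functions on $K_i$. In such a space the Haar measure of $\{|\psi|<\epsilon\max|\psi|\}$ tends to zero with $\epsilon$, uniformly in $\psi$. By (1.1.2), tightness of $\psi(1)$ implies tightness of $\max|\psi|$, hence of $\langle r,[f_i,f]\rangle$. The vectors $[f_i,f]$ span height $-m$, which completes the induction. The same argument on the right treats $u$.

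Next, $e^{\alpha_i(X)}=|m_{11}|^4$, where $m$ is the $SL_2$ part of $g_i$. Since $\|m\|\ge1$, the variable $|(kmk')_{11}|$ is bounded below in Haar probability, uniformly in $m$. Weighting by a nonnegative power of this variable preserves the bound. So each $\alpha_i(X)$ is bounded below in probability. The relation $\sum a_i\alpha_i(X)=0$ now shows that $X$ is tight.

By (1.1.1), the action of $k\in K_i$ is continuous off $\{a+bx_i=0\}$, a null set for any limit point. The derivative $|a+bx_i|^{2\Lambda(h_i)}$ is uniformly integrable, since the law of $x_i$ is fixed. The same holds on the right. So every limit point is $\Lambda$-biinvariant, and by §4 there is only one. //

### §5.2. Toeplitz determinants

Realize $G/C_0$ as the group of polynomial loops $g:\mathbb R\to\dot G$ with $g(\theta+1)=\varsigma(g(\theta))$. Here $\dot G$ is simple and simply connected, and $\varsigma$ is a diagram automorphism, possibly trivial. The group $K$ maps onto the loops in the compact form $\dot K$.

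Fix a faithful unitary representation of $\dot K$. For a Lipschitz twisted loop $g$ in $\dot K$, let $T_g$ and $C_g$ be its Toeplitz and Hankel operators over a full period, and put
$$\Delta(g)=\det(T_g^*T_g)=\det(1-C_g^*C_g)\in[0,1].$$
This is the squared modulus of the vacuum coefficient of $g$ in the fermionic Fock representation. The vacuum is a highest weight vector for $\mathfrak g$, with a dominant weight $\Lambda_*$ of positive level. We use three standard facts ([PS, Chs. 6, 8–10], [CG]).

1. If $\Delta(g)>0$, the Riemann–Hilbert factorization of $g$ defines a point of $\mathcal G/C_0$. This is compatible with the action of $K\times K$, and $\Delta(kgk')/\Delta(g)=|\sigma_{\Lambda_*}(kgk')/\sigma_{\Lambda_*}(g)|^2$.

2. If $\|g-1\|_\infty\le1/2$, then $-\log\Delta(g)\le2\operatorname{tr}C_g^*C_g\le C\|g'\|_\infty$.

3. Let $x\in\dot{\mathfrak k}^\varsigma$, let $q\geq1$ be an integer, and put $k_z(\theta)=\exp(\operatorname{Re}(ze^{2\pi iq\theta})x)$. Normal ordering in the Heisenberg group shows that $e^{C_xq|z|^2}\Delta(k_zg)$ is the squared modulus of an entire function of $z$.

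### §5.3. The approximating measures

We first define a law $\mathsf m$ on $C^1$ paths $c:[0,1]\to\dot K$. The point $c(0)$ is Haar distributed and independent of $a=c'c^{-1}$. The law of $a$ has density proportional to $\exp(-\int|a|^4dt)$ with respect to Brownian motion in $\dot{\mathfrak k}$ with standard Gaussian initial value. Put
$$J(c)=a(0)+\int_0^1[a,da]+4\int_0^1|a|^2a\,dt,$$
$$U(c)=1+\|a\|_\infty^2+\int_0^1|a|^4dt+\sup_t\Big|\int_0^t[a,da]\Big| .$$

Then $e^{\epsilon U}$ is integrable for small $\epsilon$, and $e^{\lambda|J|}$ is integrable for every $\lambda$. Indeed the martingale $\int[a,da]$ has bracket at most $C\int|a|^2$. The quartic weight absorbs any multiple of $\int(|a|^2+|a|^3)$. So both claims follow from the exponential supermartingale inequality and Gaussian tail bounds.

For a smooth path $k$, with $b=k^{-1}k'$, the map $c\mapsto kc$ sends $a$ to $Ad(k)(a+b)$. By Girsanov's theorem,
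$$\begin{aligned}-\log\frac{d\mathsf m(kc)}{d\mathsf m(c)}={}&\langle a(0),b(0)\rangle+\tfrac12|b(0)|^2+\int\langle b'+[b,a],da\rangle\\&+\tfrac12\int|b'+[b,a]|^2dt+\int\big(|a+b|^4-|a|^4\big)dt .\end{aligned}$$
If $b=O(N^{-1})$ and $b',b''=O(N^{-2})$, integration by parts gives
$$\log\frac{d\mathsf m(kc)}{d\mathsf m(c)}=-\langle b(0),J(c)\rangle+O(U/N^2),\qquad J(kc)=Ad(k(0))J(c)+O(U/N). \tag{5.3.1}$$

Let $Q_N$ be the law of independent variables $(g_j,c_j,d_j)_{0\le j<N}$, with $g_j$ Haar distributed in $\dot K$ and $c_j,d_j$ of law $\mathsf m$. Put $g_N=\varsigma(g_0)$. Let $\gamma_j$ be a minimal geodesic from $c_j(0)^{-1}g_jd_j(0)$ to $c_j(1)^{-1}g_{j+1}d_j(1)$, chosen as a Borel function of its endpoints. Then
$$g\big((j+t)/N\big)=c_j(t)\,\gamma_j(t)\,d_j(t)^{-1}$$
defines a Lipschitz twisted loop.

A smooth twisted loop $k$ acts on the sample space by $g_j\mapsto k(j/N)g_j$ and $c_j(t)\mapsto k((j+t)/N)c_j(t)$. This fixes the $\gamma_j$ and sends $g$ to $kg$. There is a commuting right action through the $g_j$ and $d_j$. By (5.3.1), the left Radon–Nikodym derivative $\varrho_k$ of $Q_N$ satisfies
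$$\log\varrho_k=-\frac1N\sum_j\big\langle(k^{-1}k')(j/N),J(c_j)\big\rangle+O(\bar U/N),\qquad\bar U=\frac1N\sum_jU(c_j). \tag{5.3.2}$$

Fix $s>0$, and let $P_N$ be the probability measure proportional to $\Delta(g)^sQ_N$. Consider the event that all $g_j,c_j(0),d_j(0)$ are close to $1$ and all $c_j',d_j'$ are uniformly small. It has $Q_N$-probability at least $e^{-CN}$, and on it $\Delta\ge e^{-CN}$ by fact 2. Since $\Delta\le1$,
$$P_N\le e^{C'N}Q_N .$$
The exponential moments and Chernoff's inequality now give two conclusions, each holding with $P_N$-probability tending to one:
$$\bar U\le C'',\qquad\frac1N\sum_j|J(c_j)|\,1_{\{|J(c_j)|>R\}}\le\epsilon. \tag{5.3.3}$$
Here $\epsilon>0$ is arbitrary, and $R=R(\epsilon)$ is large.

### §5.4. Asymptotic invariance

**(5.4.1) Lemma.** *$\sup_{k\in K_i}|\log\varrho_k|\to0$ in $P_N$-probability. The same holds for the right action.*

*Proof.* Fix $R$. Let $\mathcal J_N$ be the step function whose value on $[j/N,(j+1)/N)$ is the nearest point to $J(c_j)$ in the ball of radius $R$. It lies in a weak$^*$ compact ball of $L^\infty([0,1],\dot{\mathfrak k})$. Let $\vartheta$ be a limit point of its laws. By (5.3.2) and (5.3.3) it suffices to show that $\vartheta$ is the point mass at $0$.

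Take $k_z$ as in fact 3, and let $\operatorname{Av}$ denote the average over $|z|=q^{-1/2}$. By subharmonicity,
$$\operatorname{Av}\log\big(\Delta(k_zg)/\Delta(g)\big)\ge-C_x .$$
The main term of (5.3.2) is odd in $z$, so $\operatorname{Av}\log\varrho_{k_z}\to0$ in probability for fixed $q$. By Jensen's inequality, the average Radon–Nikodym derivative of $P_N$ under $k_z$ is at least $e^{-sC_x}-o(1)$, with probability tending to one.

By (5.3.1), $k_z$ acts on $\mathcal J_N$ by $Ad\,k_z$, up to an error $O(\bar U/N)$ in $L^1$. Passing to the limit,
$$\vartheta\le e^{sC_x}\operatorname{Av}\,(Ad\,k_z)_*\vartheta\qquad\text{for every }q. \tag{5.4.2}$$

Let $y(\theta)$ be the component of $\mathcal J$ along an eigenvector of $ad\,x$ with eigenvalue $i\omega\ne0$. Fix $m\in\mathbb Z$. Under $Ad\,k_z$ the Fourier coefficient $\hat y(m)$ changes by $O(q^{-1/2})$, and $\hat y(m+q)$ becomes
$$\hat y(m+q)+\frac{i\omega}2\big(z\,\hat y(m)+\bar z\,\hat y(m+2q)\big)+O(1/q).$$
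By Parseval's identity, $\sum_q\int|\hat y(q)|^2d\vartheta<\infty$. So along a subsequence both $\sqrt q\,\hat y(m+q)$ and $\hat y(m+2q)$ tend to zero in $\vartheta$-probability.

Along this subsequence,
$$\sqrt q\,|\hat y(m+q)|-\tfrac12|\omega|\,|\hat y(m)|\to0$$
in probability for the averaged measure in (5.4.2), and therefore also for $\vartheta$. Hence $\hat y(m)=0$ almost surely.

Thus $\mathcal J$ commutes with $\dot{\mathfrak k}^\varsigma$. This subalgebra has trivial centralizer in $\dot{\mathfrak k}$ [Kac, Prop. 8.3], so $\mathcal J=0$. The right action is treated in the same way. //

### §5.5. Completion of the proofs

*Proof of (0.1.3).* Only existence remains. By (5.4.1), the $K_i\times K_i$-orbit density of $P_N$ is $1+o(1)$ times the normalization of $\Delta(kgk')^s$, uniformly on the orbit and with probability tending to one. By (1.1.2) and fact 1, the images of $P_N$ in $\mathcal G/C_0$ satisfy the hypothesis of (5.1.1) for the weight $s\Lambda_*$. So $\mu_{s\Lambda_*}$ exists for every $s>0$.

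The $K_i\times K_i$-orbit densities of $\mu_{s\Lambda_*}$ are proportional to $|(kmk')_{11}|^{2s\Lambda_*(h_i)}$, for $2\times2$ matrices $m$ of norm one. As $s\to0$ they tend to $1$ in $L^1$, uniformly in $m$. A second application of (5.1.1) gives $\mu_0$.

Any $\Lambda$ has the same level as some $s\Lambda_*$ with $s\ge0$. By (4.1.2) the measure $e^{(\Lambda-s\Lambda_*)(X)}\mu_{s\Lambda_*}$ is finite, and its normalization is $\Lambda$-biinvariant. Its projection to $\mathcal F$ is left $\Lambda$-invariant. //

*Proof of (0.1.4).* The Wiener measures are asymptotically invariant in total variation under left and right translation by $K$. This is a theorem of the Malliavins; see [P1, III, (4.1.1)]. They are therefore asymptotically equal to their $K_i\times K_i$-averages, and (5.1.1) gives (a).

For (b), the case $v_j=w_j=v_\lambda$ is (0.1.3)(d). Since $Kv_\lambda$ spans $L(\lambda)$, all the integrals converge. They define a $K\times K$-invariant Hermitian form on matrix coefficients. Such a form is contravariant for $\mathfrak g\oplus\mathfrak g$. So it is determined by its values on extreme weight vectors, and inequivalent modules are orthogonal. //
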